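# Tight Lower Bounds for Polygon Overlap and Containment

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximum overlap under translation of two simple polygons with $n$ and $m$ vertices can be computed in $\tilde O((nm)^2)$ time. Mount, Silverman and Wu asked in 1996 whether this can be improved. We show that time $(nm)^{2-o(1)}$ is necessary, even for deciding containment, unless CNF-SAT with unrestricted clause width can be solved exponentially faster than by exhaustive search. For containment under rigid motions we prove the tight bound $(nm)^{3-o(1)}$. The same method gives tight bounds for several classical 3SUM-hard problems, whose lower bounds lost their basis when the 3SUM and $k$-AP hypotheses were refuted. It also gives tight bounds for depth and covering problems in every fixed dimension.

## 1. Introduction

Let $P$ and $Q$ be simple polygons with $n$ and $m$ vertices. The *overlap problem* asks for a placement $T$ maximizing $\mathrm{area}(P\cap T(Q))$. The *containment problem* asks whether $T(Q)\subseteq P$ for some placement $T$. Containment reduces to overlap. We consider four kinds of placement, each with $d$ degrees of freedom:

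- translations ($d=2$);
- rigid motions, meaning translation and rotation ($d=3$);
- translation and scaling ($d=3$);
- translation, rotation and scaling ($d=4$).

When scaling is allowed, the input includes a lower bound on the scale factor. This is the decision version of finding the largest copy of $Q$ in $P$.

### Previous results

Vertex–edge contacts define $O(nm)$ surfaces in the space of placements, and their arrangement has size $O((nm)^d)$. The best known algorithms for translations and rigid motions essentially traverse this arrangement. In the table, $m\le n$, and lower bounds omit $o(1)$ in the exponent.

| Problem | Upper bound | Previous lower bounds | This paper |
|---|---|---|---|
| Overlap, translation | $\tilde O((nm)^2)$ [MSW96] | $nm$ [KN22]; $\max(n^2,nm^2)$† [A+26] | $(nm)^2$ |
| Containment, translation | $O((nm)^2)$ [AB89, H96] | $nm$ [KN22]; $n^2$† [BH01, A+26] | $(nm)^2$ |
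| Containment, rigid motion | $\tilde O((nm)^3)$ [AB89] | $n^2$† for $m=n$ [BH01] | $(nm)^3$ |
| Largest copy, no rotation | | $n^2$ [KN22] | $(nm)^3$ |
| Largest copy, with rotation | | $n^3$† for $m=n$ [KN22] | $(nm)^4$ |

Abrahamsen et al. [A+26] ask, as their first open problem, for the optimal running time of overlap and containment when $m$ is more than polylogarithmic in $n$.

The gaps have since widened. The bounds marked † assume the 3SUM or 5-SUM hypothesis, and both hypotheses are false [AV26, CIMY26]. Fischer [F26a] re-based many 3SUM-hard problems of Gajentaan and Overmars [GO95] on the $k$-AP hypothesis, but that hypothesis is false too [F26b, HC26]. ETH and fixed-width SETH have also been refuted (see [F26b, SH26]).

We use the following older assumption, which places no restriction on clause width.

**CNF-SAT Hypothesis** [C+16]. *For no $\varepsilon>0$ can satisfiability of CNF formulas with $v$ variables and $M$ clauses be decided in time $2^{(1-\varepsilon)v}M^{O(1)}$.*

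This hypothesis remains open after the refutations [SH26, AE26]. The new SAT algorithms take time $2^{O(L/\sqrt{\log L})}$ on formulas of length $L$ [SH26], which gives nothing once $L\ge v\log v$.

Our reductions are deterministic. The lower bounds therefore hold in any RAM model, deterministic or randomized, for which the hypothesis is assumed.

### New results

**Theorem 1.** *Assume the CNF-SAT Hypothesis. Fix one of the four kinds of placement, with $d$ degrees of freedom, and fix $\alpha,\varepsilon>0$. Neither containment nor overlap of simple polygons can be solved in time $O((nm)^{d-\varepsilon})$. This holds even when $m=\Theta(n^\alpha)$ and all coordinates are integers of $O(\log n)$ bits.*

*Suppose the hypothesis holds already for polynomial-size formulas: for each $\varepsilon'>0$ there is $c'$ such that formulas with $v^{c'}$ clauses cannot be solved in time $O(2^{(1-\varepsilon')v})$. Then for each $\varepsilon>0$ there is $c$ such that time $O(n^{d-\varepsilon})$ is impossible even for $m\le\log^c n$.*

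Thus the exponents of [MSW96, AB89, H96] are conditionally optimal for every polynomial relation between $n$ and $m$.

**Theorem 2.** *Assume the CNF-SAT Hypothesis, and fix $d\ge2$ and $\varepsilon>0$.*

*(a) None of the following can be done in time $O(N^{d-\varepsilon})$:*

- *deciding whether $N$ slabs cover a cube in $\mathbb R^d$;*
- *finding a point of $\mathbb R^d$ in the largest number of $N$ given halfspaces;*
- *computing the Tukey depth of a point with respect to $N$ points in $\mathbb R^{d+1}$.*

*(b) None of the following planar problems can be solved in time $O(N^{2-\varepsilon})$:*

- *computing the area of a union of $N$ triangles, or deciding whether the union has a hole or covers a given triangle;*
- *deciding whether two segments see each other among $N$ segments;*
- *motion planning for a rod among $N$ segments.*

These exponents match the standard arrangement-based algorithms.

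Abrahamsen et al. also ask whether overlap is harder than containment for any class of polygons. For orthogonal polygons under translation, containment takes $\tilde O(nm)$ time [H96] and overlap takes $\tilde O((nm)^{3/2})$ time [A+26]. A short separate argument gives a conditional separation.

**Theorem 3.** *Maximum-weight triangle in a $k$-vertex graph with polynomially bounded integer edge weights reduces, in $\tilde O(k^2)$ time, to overlap under translation of orthogonal polygons with $n=O(k^2)$ and $m=O(1)$.*

So orthogonal overlap is polynomially harder than orthogonal containment, unless maximum-weight triangle has a $k^{2+o(1)}$-time algorithm.

### The idea

Encode half of a truth assignment in the residues of an integer $x$ modulo small primes. Encode the other half in the residues of an integer $y$ modulo *different* primes. Both integers can be taken below $2^{v/2+o(v)}$.

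A short clause depends only on $x\bmod a$ and $y\bmod b$, for small coprime $a$ and $b$. Hence it depends only on the single linear form $bx+ay$, modulo $ab$. The points $(x,y)$ that violate it can therefore be removed by $2^{v/2+o(v)}$ parallel strips. These strips form a periodic pattern, so about $nm$ of them can be generated by $n$ slits in $P$ and $m$ needles in $Q$.

Over $\mathbb Z$, this handles formulas with $2^{o(v/\log v)}$ clauses. The logarithmic loss arises because the primes grow. To obtain the hypothesis in full, we replace $\mathbb Z$ by a ring of algebraic integers with $\Omega(v)$ prime ideals of norm 2.

Chinese remainder encodings of SAT go back to Stockmeyer and Meyer [SM73]. Comb-shaped polygons appear in [BH01, KN22, A+26]. Class field towers were used for Chinese remainder codes by Lenstra and by Guruswami (see [G03]). Saha, Xu and Ye [SXY26] used techniques from OpenAI's disproof of the unit distance conjecture to remove a similar loss in a reduction to Furthest Pair.

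## 2. Comb systems

Throughout, $\Gamma=10^5$. A *comb system* in dimension $d$ with margin $\eta\in(0,1)$ is a list of $K$ *combs* $(\ell_j,A_j,B_j)$, where:

- $\ell_j(\xi)=\xi_1+\sum_{i\ge2}c_{ji}\xi_i$ is a linear form with all $c_{ji}\in[0,1]$;
- $A_j\subseteq[-1/\eta,1/\eta]$ is a finite union of open intervals with disjoint closures, called *obstacles*;
- $B_j\subseteq[-1/\eta,1/\eta]$ is a finite nonempty set of *teeth*.

We require $\eta$ to be a power of two. All coefficients, endpoints and teeth must be integer multiples of $\eta$.

A point $\xi\in\mathbb R^d$ is *free* if $\ell_j(\xi)+b$ has distance at least $\eta$ from $A_j$ for all $j$ and all $b\in B_j$. It is *blocked* if $\ell_j(\xi)+b+[-\eta,\eta]\subseteq A_j$ for some $j$ and some $b\in B_j$.

The system is a *yes-system* if some point of $[-1,1]^d$ is free. It is a *no-system* if every point of $[-\Gamma,\Gamma]^d$ is blocked.

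**Proposition 4.** *For all $d\ge2$ and $\gamma>0$ there is $\beta\in(0,1)$ such that the following holds for large $v$. Suppose we are given a CNF formula with $v$ variables and $M$ clauses of width at most $\beta v$, and an integer $1\le t\le2^{v/d}$. Then in time $(M+d)2^{v/d+\gamma v}$ we can construct a comb system in dimension $d$ such that:*

1. *there are $M+d$ combs, and $\eta=2^{-O(v)}$;*
2. *each comb has at most $2t+1$ teeth and at most $2^{v/d+\gamma v}/t$ obstacles;*
3. *it is a yes-system if the formula is satisfiable, and a no-system otherwise.*

Sections 3 and 4 prove this proposition.

## 3. Number fields

Let $F\subset\mathbb R$ be a totally real number field of degree $D$, with ring of integers $R$. Suppose its discriminant is at most $\rho^D$, for a constant $\rho\ge1$.

Write $z=z^{(1)},z^{(2)},\dots,z^{(D)}$ for the images of $z\in F$ under the real embeddings, and put $z^*=(z^{(2)},\dots,z^{(D)})$. The vectors $(z,z^*)$ with $z\in R$ form a lattice in $\mathbb R^D$. A nonzero $z\in R$ has $\prod_e|z^{(e)}|\ge1$. By the AM–GM inequality, nonzero lattice vectors therefore have length at least $\sqrt D$.

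Call $z\in R$ *tame* if $\|z^*\|_2\le\rho\sqrt D$. A tame element satisfies $\|z^*\|_1\le\rho D$.

We represent $R$ by the multiplication table of an LLL-reduced basis, which has size polynomial in $D$. Arithmetic, approximation of the embeddings and factorization of the ideal $2R$ take polynomial time. So does computing a maximal order from an order with factored discriminant. See [L92].

**Lemma 5.** *Let $C\ge1$ be a constant.*

*(a) If $z\in R$ is nonzero and $\sum_{e\ge2}|z^{(e)}|^{1/2}\le CD$, then $|z|\ge(2C)^{-2D}$.*

*(b) The lattice $R$ has covering radius at most $\rho\sqrt D/2$. For every nonzero ideal $\mathfrak a$, of norm $N\mathfrak a$, every residue class modulo $\mathfrak a$ contains a tame element within distance $\rho\sqrt D\,N\mathfrak a$ of any given real number.*

*(c) Given $L\ge2$, in time $2^{O(D)}L\log^{O(1)}L$ we can compute a list of elements of $R$ that includes every $z$ with $|z|\le L$ and $\|z^*\|_1\le CD$. All listed elements satisfy $\|z^*\|_1\le(C+1)D$. Each unit interval contains $2^{O(D)}$ of them.*

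*Proof.* (a) This is trivial for $D=1$. Otherwise, AM–GM gives
$$\prod_{e\ge2}|z^{(e)}|\le\Big(\frac{CD}{D-1}\Big)^{2(D-1)}\le(2C)^{2D},$$
while the product over all $e$ is at least 1.

(b) Consider the lattice $\Lambda=\{(z/N\mathfrak a,\ z^*):z\in\mathfrak a\}$. Its dual is $\{(yN\mathfrak a,\ y^*):y\in(\mathfrak a\mathfrak d)^{-1}\}$. Here $\mathfrak d$ is the different, whose norm is the discriminant.

The product of the coordinates of a nonzero dual vector is at least $\rho^{-D}$ in absolute value. So its length is at least $\sqrt D/\rho$. Banaszczyk's transference theorem [B93] states that the covering radius of a $D$-dimensional lattice, times the length of a shortest nonzero dual vector, is at most $D/2$. Hence $\Lambda$ has covering radius at most $\rho\sqrt D/2$.

Taking $\mathfrak a=R$ gives the first claim. For the class of $z_0$ and a real number $u$, approximate the point $((u-z_0)/N\mathfrak a,\,-z_0^*)$ by a point of $\Lambda$, and add the corresponding element of $\mathfrak a$ to $z_0$.

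(c) There are $2^{O(D)}$ integer vectors in dimension $D-1$ with $\ell_1$-norm $O(D)$. So the region $|z|\le L$, $\|z^*\|_1\le CD$ meets $2^{O(D)}L$ grid cubes of side $1/2$.

A lattice point in such a cube is within $\sqrt D/4$ of its centre. All other lattice points are then at distance at least $3\sqrt D/4$ from the centre. A closest-vector computation therefore finds the point, even with approximate embeddings. This takes deterministic time $2^{O(D)}$ times a polynomial in the input length [MV13].

Do this for each cube. Keep the answers within $\sqrt D/4$ of the centre, discard those farther than $\sqrt D/2$, and treat the rest arbitrarily. Every kept element has $\|z^*\|_1\le CD+D/4+D/2$. Finally, (a) applied to differences shows that distinct listed elements are at least $2^{-O(D)}$ apart. ∎

**Lemma 6.** *There is a constant $\rho$ such that, for every power of two $D$, we can construct in time $2^{O(D)}$ a totally real field of degree $D$ and discriminant at most $\rho^D$ in which 2 splits completely.*

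*Proof. Existence.* We use the Golod–Shafarevich criterion in the following standard form (see [TV02, G03]). Let $S$ be a finite set of places of a number field, including all infinite places. If the $S$-class group has 2-rank at least $2+2\sqrt{|S|+1}$, then the maximal unramified pro-2 extension in which all places of $S$ split completely is infinite.

Take distinct primes $q_1,\dots,q_{10}\equiv1\pmod 8$. Let $\rho=\sqrt{q_1\cdots q_{10}}$ and $F_1=\mathbb Q(\rho)$. Let $S$ consist of the two real places of $F_1$ and its two places above 2.

The genus field $\mathbb Q(\sqrt{q_1},\dots,\sqrt{q_{10}})$ is unramified over $F_1$, with Galois group $(\mathbb Z/2)^9$, and $S$ splits completely in it. So the $S$-class group has 2-rank at least $9>2+2\sqrt5$, and the criterion applies.

An infinite pro-2 group has an infinite chain of open subgroups, each of index 2 in the previous one. We obtain a tower $\mathbb Q\subset F_1\subset F_2\subset\cdots$ of quadratic extensions. Every $F_i$ is totally real, has root discriminant $\rho$, and is completely split at 2.

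*Construction.* Call a field *admissible* if it has the properties in the lemma for its own degree. Let $E/F$ be a quadratic extension of admissible fields, where $F$ has degree $D'$. We first show that this extension has a small generator.

By Lemma 5(b), the lattice of integers of $E$ has covering radius at most $\kappa=\rho\sqrt{2D'}/2$. Choose a vector of length $2\kappa$ orthogonal to the span of $F$. A nearest lattice point $\omega$ lies outside $F$ and has length at most $3\kappa$.

Let $\bar\omega$ be its conjugate over $F$, and put $a=(\omega-\bar\omega)^2$. Then $a$ is an integer of $F$ and $E=F(\sqrt a)$. Summing over the embeddings of $F$,
$$\sum_e|a^{(e)}|=\tfrac12\|\omega-\bar\omega\|_2^2\le18\kappa^2=9\rho^2D'.$$

By Lemma 5(c), we can list $2^{O(D')}$ candidates that include all such $a$. For each totally positive nonsquare candidate, the order $R[\sqrt a]$ has discriminant $2^{O(D')}$. We factor this discriminant by trial division, compute the maximal order, and test admissibility.

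Starting from $\mathbb Q$, explore all chains of admissible quadratic extensions up to degree $D$. The number of chains and the total time are $2^{O(1+2+4+\cdots+D)}=2^{O(D)}$. By the existence part, some chain reaches degree $D$. ∎

## 4. From formulas to combs

We prove Proposition 4. Let $\mu>0$ be a small constant, chosen at the end, and put $\beta=\mu^2$. Constants in $O(\cdot)$ in this section may depend on $d$, but not on $\mu$.

### Encoding assignments

Take the field of Lemma 6 with $\mu v\le D<2\mu v$. Put
$$r=\lfloor D/d\rfloor,\qquad s=\lceil v/(dr)\rceil=O(1/\mu).$$
After adding dummy variables, split the variables into $d$ *groups*, each consisting of $r$ *blocks* of $s$ variables.

Give each block its own prime ideal $\mathfrak p$ above 2, and call $\mathfrak p^s$ the *modulus* of the block. The moduli are pairwise coprime. Identify $R/\mathfrak p^s\cong\mathbb Z/2^s$ with the set of assignments to the block.

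A vector $x\in R^d$ now *encodes* an assignment: each block of group $i$ is read from the residue of $x_i$ modulo the block's modulus. Put
$$U=\lceil\rho\sqrt D\rceil\,2^{sr}=2^{v/d+O(\mu v)},\qquad H=\lceil\rho\sqrt D\rceil\,2^{s\lfloor\beta v\rfloor}=2^{O(\mu v)}.$$
By the Chinese remainder theorem and Lemma 5(b), every assignment is encoded by some $x$ with tame coordinates and $\|x\|_\infty\le U$.

### One linear form per clause

Fix a clause. Let $\mathfrak q_i$ be the product of the moduli of the blocks of group $i$ that the clause touches. Let $\mathfrak q=\prod_i\mathfrak q_i$. Then $\rho\sqrt D\,N\mathfrak q\le H$.

By Lemma 5(b), there are tame elements $c_1,\dots,c_d\in[1,3H]$ with
$$c_i\equiv1\pmod{\mathfrak q_i},\qquad c_i\equiv0\pmod{\mathfrak q_{i'}}\quad\text{for }i'\ne i.$$
Put $L(x)=\sum_ic_ix_i$. For $x\in R^d$ we have $L(x)\equiv x_i\pmod{\mathfrak q_i}$ for every $i$. So there is a union $G\subseteq R$ of residue classes modulo $\mathfrak q$ such that, for all $x\in R^d$,
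$$L(x)\in G\iff\text{the assignment encoded by }x\text{ satisfies the clause.}\tag{1}$$
Membership in $G$ is tested by reading the residues of the touched blocks.

Call $(L,\mathfrak q,G)$ a *constraint*. Add $d$ *coordinate constraints*, with $L(x)=x_i$ and $\mathfrak q=G=R$.

### One comb per constraint

Set
$$V=12d\Gamma HU,\qquad W=V/t,\qquad C_0=d\rho^2+\rho,\qquad C_1=C_0+1+\rho,$$
$$\eta_1=\frac{(2(d+1)C_1)^{-2D}}{10dH}.$$
Since $t\le2^{v/d}\le U$, we have $4H\le W\le V$. Let $\mathcal Z$ be the list from Lemma 5(c) for the constant $C_0$ and the range $|z|\le2V$.

For a constraint $(L,\mathfrak q,G)$, define
$$A=(-W,W)\setminus\bigcup_{z\in\mathcal Z\cap G}[z-\eta_1,z+\eta_1].$$
For each integer $j$ with $|j|\le t$, use Lemma 5(b) to choose a tame element of $\mathfrak q$ within distance $H$ of $jW$. These elements form $B$.

**Claim 1.** *If the formula is satisfiable, there is $x$ with $\|x\|_\infty\le U$ such that $\mathrm{dist}(L(x)+b,A)\ge\eta_1$ for every constraint and every $b\in B$.*

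*Proof.* Let $x$ have tame coordinates, satisfy $\|x\|_\infty\le U$, and encode a satisfying assignment. Put $z=L(x)+b$. Then $z\in G$, because $L(x)\in G$ and $b\in\mathfrak q$.

By Cauchy–Schwarz, $\|z^*\|_1\le d\rho^2D+\rho D=C_0D$. So either $z\in\mathcal Z\cap G$ or $|z|>2V$. In both cases $\mathrm{dist}(z,A)\ge\eta_1$. ∎

**Claim 2.** *Let $x\in\mathbb R^d$ with $\|x\|_\infty\le4\Gamma U$. Suppose that $L(x)+b+[-\eta_1,\eta_1]\not\subseteq A$ for every constraint and every $b\in B$. Then the formula is satisfiable.*

*Proof.* Fix a constraint. Since $|L(x)|\le V=tW$, some $b\in B$ satisfies
$$|L(x)+b|\le W/2+H\le3W/4.$$
By assumption, $L(x)+b$ is then within $2\eta_1$ of some $z\in\mathcal Z\cap G$. The element $\hat z=z-b$ satisfies
$$\hat z\in G,\qquad|L(x)-\hat z|\le2\eta_1,\qquad\|\hat z^*\|_1\le C_1D.\tag{2}$$

Applying (2) to the coordinate constraints gives $\hat x\in R^d$ with $|x_i-\hat x_i|\le2\eta_1$ and $\|\hat x_i^*\|_1\le C_1D$.

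Now take a clause constraint, with its element $\hat z$, and let $y=L(\hat x)-\hat z\in R$. On the one hand,
$$|y|\le2\eta_1(3dH+1)<(2(d+1)C_1)^{-2D}.$$
On the other hand, subadditivity of the square root and Cauchy–Schwarz give
$$\sum_{e\ge2}|y^{(e)}|^{1/2}\le\sum_i\sqrt{\|c_i^*\|_1\|\hat x_i^*\|_1}+\sqrt{D\|\hat z^*\|_1}\le(d+1)C_1D.$$
Lemma 5(a) forces $y=0$. Thus $L(\hat x)\in G$ for every clause. By (1), $\hat x$ encodes a satisfying assignment. ∎

### Normalization and cost

Substitute $\xi=(x_1,\,x_2-x_1,\dots,x_d-x_1)/(2U)$. Then $\|x\|_\infty\le U$ implies $\|\xi\|_\infty\le1$, and $\|\xi\|_\infty\le\Gamma$ implies $\|x\|_\infty\le4\Gamma U$.

Let $c\in[1,3dH]$ be the sum of the coefficients of $L$. Then
$$L(x)=2Uc\,\Big(\xi_1+\sum_{i\ge2}\frac{c_i}{c}\,\xi_i\Big).$$
Take the bracket as the form $\ell$, and divide $A$ and $B$ by $2Uc$. The two claims now give property 3 with margin $\eta_0=\eta_1/(6dHU)=2^{-O(v)}$.

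Round all data to a dyadic grid of spacing $2^{-O(v)}$, and drop obstacles that become empty. Choose the grid so fine that each endpoint, and each value $\ell(\xi)+b$ with $\|\xi\|_\infty\le\Gamma$, moves by at most $\eta_0/4$. Distinct obstacles were at least $2\eta_0$ apart, so their closures stay disjoint. Property 3 survives with every margin at most $\eta_0/2$. A sufficiently small power of two $\eta=2^{-O(v)}$ now meets all requirements of Section 2.

Each comb has at most $2t+1$ teeth and at most $2^{O(D)}W=2^{v/d+O(\mu v)}/t$ obstacles. All the elements $c_i$ and $b$ lie in $\mathcal Z$, so each comb can be built by scanning $\mathcal Z$ in sorted order. This takes time $2^{v/d+O(\mu v)}$. Choosing $\mu$ small enough proves Proposition 4. ∎

*Remark.* For clauses of width $o(v/\log v)$, the same proof works with $R=\mathbb Z$. Take $s=\lceil2\log_2v\rceil$, use distinct primes in $[2^s,2^{s+1}]$ as moduli, map residues onto block assignments, and replace $s$ by $s+1$ in $U$ and $H$. This elementary version suffices for formulas with $2^{o(v/\log v)}$ clauses.

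## 5. From combs to polygons

**Proposition 7.** *Fix one of the four kinds of placement, with $d$ degrees of freedom. From a comb system in dimension $d$ we can construct a containment instance $(P,Q)$ that is feasible for a yes-system and infeasible for a no-system. Both polygons are simple. $P$ has $O(K+\#\text{obstacles})$ vertices and $Q$ has $O(\#\text{teeth})$ vertices. The coordinates are integers of $O(\log(K/\eta))$ bits, and the time per vertex is polynomial in $\log(K/\eta)$.*

*Proof.* Identify the plane with $\mathbb C$. Set
$$\theta=\frac{\eta}{100\Gamma},\qquad h=10\Gamma\sigma,\qquad g=\frac{100\Gamma\sigma}{\eta},$$
where $\sigma$ is the largest power of two for which $40Kg\le\theta$. If scaling is allowed, we require scale factor at least $1-\sigma$.

**Placements.** Write a placement as $T(z)=z+\tau+\lambda z$, with $\tau,\lambda\in\mathbb C$. Put
$$p(T)=(\mathrm{Re}\,\tau,\ \mathrm{Im}\,\tau,\ \mathrm{Im}\,\lambda,\ \mathrm{Re}\,\lambda)/\sigma.$$
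The first two coordinates are *active*. The third is active if rotation is allowed, and the fourth if scaling is allowed. We identify $\mathbb R^d$ with the active coordinates, and extend each $\ell_j$ to $\mathbb R^4$ by zero coefficients.

Every $\xi\in[-1,1]^d$ is the active part of $p(T)$ for an allowed placement $T$ with $\|p(T)\|_\infty\le1$. For rigid motions, take $\mathrm{Re}\,\lambda=\sqrt{1-(\mathrm{Im}\,\lambda)^2}-1$. In the other cases, set the inactive coordinates to zero.

**Realizing a form by a position.** Suppose $\ell_j$ has coefficients $(1,c_2,c_3,c_4)$. Define
$$f_j(z)=\mathrm{Re}\,z+c_2\,\mathrm{Im}\,z,\qquad w_j^\circ=\frac{(c_4+c_2c_3)+i(c_2c_4-c_3)}{1+c_2^2}.$$
Then $|w_j^\circ|\le\sqrt2$, and direct expansion gives
$$f_j(\tau+\lambda w_j^\circ)=\sigma\,\ell_j(p(T)).\tag{3}$$

We move these positions slightly apart. Take a dyadic grid with spacing in $[\theta/(4K),\theta/(2K))$. Choose a grid point $w_j$ within distance $\theta$ of $w_j^\circ$ whose column index is $j$ modulo $K$. The real parts of the $w_j$ then differ pairwise by at least $\theta/(4K)\ge10g$.

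Near $w_j$ we use the affine coordinates
$$u_j(z)=f_j(z-w_j)/\sigma,\qquad y_j(z)=\mathrm{Im}(z-w_j).$$

**The polygons.** Let $\Delta$ be the triangle with base vertices $a_\pm=\pm100-10i$ and apex $90i$. Let $\Delta^+=(1+20\sigma)\Delta$. Since $\Delta$ contains the disk of radius 10 about the origin, $\Delta^+$ contains the $200\sigma$-neighbourhood of $\Delta$.

The polygon $Q\subset\Delta$ is the union of:

- the *base* $\Delta\cap\{\mathrm{Im}\,z\le-9\}$;
- for each $j$, the *column* $\{|\mathrm{Re}(z-w_j)|\le g,\ -9\le\mathrm{Im}\,z\le\mathrm{Im}\,w_j-2h\}$;
- for each $j$ and $b\in B_j$, a triangular *needle* with tip $(u_j,y_j)=(b,0)$ and base corners $(u_j,y_j)=(b\pm\eta/4,\,-2h)$.

The polygon $P$ is obtained from $\Delta^+$ by removing, for each $j$:

- the *shaft* $\{|\mathrm{Re}(z-w_j)|<g,\ y_j(z)>h\}$;
- the *slits* $\{u_j(z)\in A_j,\ -h<y_j(z)<2h\}$.

All needles and slits of comb $j$ satisfy $|\mathrm{Re}(z-w_j)|\le2\sigma/\eta+2h<g$. So $Q$ consists of disjoint columns standing on the base, with disjoint needles standing on the columns. Likewise, $P$ is a triangle with disjoint notches cut from above, and with disjoint slits cut into the floors of the notches.

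Both polygons are therefore simple and have the stated sizes. Their coordinates are dyadic with $O(\log(K/\eta))$ bits, and a common scaling makes them integers.

If $z$ lies in a needle of comb $j$, then $|z-w_j^\circ|\le\theta+2g\le2\theta$. So whenever $\|p(T)\|_\infty\le\Gamma$, equation (3) gives
$$\big|u_j(Tz)-u_j(z)-\ell_j(p(T))\big|=\frac{|f_j(\lambda(z-w_j^\circ))|}{\sigma}\le4\Gamma\theta<\frac\eta{10}.\tag{4}$$

**Yes-systems.** Let $\xi\in[-1,1]^d$ be free. Take a corresponding placement $T$ with $\|p(T)\|_\infty\le1$. It moves each point of $\Delta$ by less than $150\sigma<h$. Hence $T(Q)\subseteq\Delta^+$.

Suppose that $z\in Q$ and that $Tz$ lies in the shaft or a slit of comb $j$. Then $|\mathrm{Re}(z-w_j)|<2g$ and $y_j(z)>-2h$. So $z$ lies in the needle of some $b\in B_j$.

Since $y_j(z)\le0$, we have $y_j(Tz)<h$, so $Tz$ is not in the shaft. By (4), $u_j(Tz)$ is within $\eta/4+\eta/10$ of $\ell_j(\xi)+b$. Since $\xi$ is free, $Tz$ is not in a slit either. This contradiction shows that $T(Q)\subseteq P$.

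**Every feasible placement is close to the identity.** Let $T$ be an allowed placement with $T(Q)\subseteq P$. We show that $\|p(T)\|_\infty\le\Gamma$.

Both $Ta_+$ and $Ta_-$ lie in $\Delta^+$. Write them as the expectations of two independent random vertices of $\Delta^+$. Let $\pi$ be the probability that these are the two different base vertices. Every other pair of vertices is at distance at most $1/\sqrt2$ times the base length. Therefore
$$200(1-\sigma)\le|Ta_+-Ta_-|\le200(1+20\sigma)\Big(\pi+\frac{1-\pi}{\sqrt2}\Big).$$
This gives $1-\pi\le72\sigma$.

By independence, each of the two random vertices equals one fixed base vertex with probability at least $\pi$. So each of $Ta_+$ and $Ta_-$ is within $72\cdot201\sigma$ of a base vertex of $\Delta^+$, and hence within $17000\sigma$ of $a_+$ or $a_-$. They cannot both be near the same one.

Thus $|Ta_\pm-Sa_\pm|\le17000\sigma$, where $S$ is either the identity or the half-turn $z\mapsto-20i-z$. Write $T(z)-S(z)=\tau'+\lambda'z$. Subtracting and averaging the values at $a_\pm$ gives $|\lambda'|\le170\sigma$ and $|\tau'|\le18700\sigma$.

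Every needle tip has modulus at most 3. If $S$ were the half-turn, $T$ would send the tips below the line $\mathrm{Im}\,z=-16$, outside $\Delta^+$. So $S$ is the identity, and $\|p(T)\|_\infty\le\Gamma$.

**No-systems.** Suppose that $T(Q)\subseteq P$ for a no-system. By the previous step, the active part of $p(T)$ is blocked by some $j$ and $b\in B_j$. Let $z$ be the tip of that needle.

Then $|y_j(Tz)|\le|\tau|+3|\lambda|<h$. By (4), $u_j(Tz)\in A_j$. So $Tz$ lies in a slit, a contradiction. ∎

## 6. Proofs of Theorems 1 and 2

We use Schuler's width reduction [S05].

**Lemma 8.** *Satisfiability of a CNF formula with $v$ variables and $M$ clauses reduces to satisfiability of at least one of at most $(M+v+1)^{v/k}$ formulas. Each has at most $v$ variables and at most $M$ clauses, all of width at most $k$. The time per formula is polynomial.*

*Proof.* Remove tautologies and repeated literals. While some clause has more than $k$ literals, branch in two ways. Either shorten the clause to its first $k$ literals, or set those literals to false and simplify. The formula is satisfiable exactly when one of the branches is.

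A root-to-leaf path has at most $M$ steps of the first kind and at most $v/k$ of the second. The positions of the steps of the second kind determine the path. ∎

**Proof of Theorem 1.** Suppose containment can be solved in time $O((nm)^{d-\varepsilon})$ for $m=\Theta(n^\alpha)$. We may assume $\varepsilon<1$. Let $\gamma>0$ be small, take $\beta$ from Proposition 4, and put $\delta=\gamma\beta/4$.

If $M>2^{\delta v}$, exhaustive search already takes time $M^{O(1)}$. Otherwise, apply Lemma 8 with $k=\lfloor\beta v\rfloor$. For large $v$ it produces at most $2^{\gamma v}$ formulas. Apply Propositions 4 and 7 to each, with
$$t=\Theta\big(2^{\alpha v/(d(1+\alpha))}\big).$$

After padding by subdividing edges, the polygons have $n=2^{v/(d(1+\alpha))+O(\gamma v)}$ and $m=\Theta(n^\alpha)$ vertices. The constant in $O(\gamma v)$ depends only on $d$ and $\alpha$. The coordinates have $O(v)=O(\log n)$ bits.

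Since $nm=2^{v/d+O(\gamma v)}$, the total time is
$$2^{O(\gamma v)}\big(2^{v/d}+2^{(1-\varepsilon/d)v}\big).$$
For small $\gamma$ this is $O(2^{(1-\varepsilon/(2d))v})$, contradicting the hypothesis. A randomized algorithm is repeated $O(v)$ times per instance.

The bound for overlap follows, because containment is feasible exactly when the maximum overlap equals the area of $T(Q)$ for some allowed $T$. For translations and rigid motions this is the test $\max_T\mathrm{area}(P\cap T(Q))=\mathrm{area}(Q)$. When scaling is allowed, overlap is measured as a fraction of $\mathrm{area}(T(Q))$, since otherwise the problem is trivial, and the test is whether the maximum equals 1.

For the second statement, take $t=1$. If $M\le v^{c'}$, then $Q$ has $O(v^{c'})$ vertices, while $n=2^{v/d+O(\gamma v)}$ after padding. So $m\le\log^{c'+1}n$ for large $v$. The saving $\varepsilon/(2d)$ does not depend on $c'$, so we may choose $c'$ from the assumption with $\varepsilon'=\varepsilon/(2d)$. ∎

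**Proof of Theorem 2.** Use Lemma 8 and Proposition 4 as above, with $t=1$. For each comb $j$, obstacle $I$ of that comb, and tooth $b\in B_j$, form the slab $\{\xi:\ell_j(\xi)\in I-b\}$. There are $N=2^{v/d+O(\gamma v)}$ slabs. By the same calculation as above, it suffices to distinguish yes-systems from no-systems using an instance of size $O(N)$.

*Covering.* The slabs cover $[-1,1]^d$ for a no-system, and do not for a yes-system. Because of the margin, this holds whether the slabs are open or closed.

*Halfspace depth.* Replace each slab by the two disjoint open halfspaces outside its closure. Add the $2d$ halfspaces $\pm\xi_i<2$. Some point lies in $N+2d$ of the halfspaces for a yes-system, and no point does for a no-system. The same holds for their closures.

*Tukey depth.* Map each of these halfspaces $\langle a,\xi\rangle>a_0$ to the point $(-a_0,a)\in\mathbb R^{d+1}$. Add $N'=2N+2d+1$ points on the positive first axis.

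Consider an open halfspace, bounded by a hyperplane through the origin, that contains the most points. It must contain the added points, so its inner normal can be scaled to $(1,\xi)$. The number of points it contains is thus $N'$ plus the maximum halfspace depth. The Tukey depth of the origin is the total number of points minus this number.

*Triangles.* Covering a box by strips reduces to each of the three triangle problems in near-linear time [GO95, Section 6].

*Visibility.* Let $d=2$, so that $\ell_j(\xi)=\xi_1+c_j\xi_2$ with $c_j\in[0,1]$. For each slab, draw the horizontal segment $(I-b)\times\{c_j\}$. The line $x=\xi_1+\xi_2y$ meets this segment exactly when $\xi$ lies in the slab.

Consider the two segments $[-4,4]\times\{-1\}$ and $[-4,4]\times\{2\}$. Every line with $\|\xi\|_\infty\le1$ meets both, and every line meeting both has $\|\xi\|_\infty\le4$. So they see each other for a yes-system, and not for a no-system.

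*Motion planning.* Following [GO95], make the rectangle $[-4,4]\times[-1,2]$, with the drawn segments inside it, the only passage between a large room below and a large room above. A rod of length 9 must move from one room to the other.

For a yes-system, the rod can slide along a free line. Conversely, the rod is longer than the diagonal of the rectangle, so it always reaches into at least one room. By continuity, at some moment it reaches into both. At that moment it gives a line of sight through the passage, which is impossible for a no-system. ∎

## 7. Orthogonal polygons: proof of Theorem 3

Give missing edges a very low weight, then shift and scale all weights. The task becomes to compute
$$\max_{i,j,u\in[k]}\big(A_{iu}+B_{ju}+C_{ij}\big)$$
for three matrices with entries in $(0,1/10]$.

Put $x_i=10ki$ and $Z=20k^2$. We build $P$ and $Q$ from four gadgets. They are placed far enough apart that different gadgets do not interact for translations $(x,y)\in\Omega=[-1,Z+1]^2$.

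**Gadget 1.** $Q$ gets the square $[-3k,0]^2$. For all $i,j$, $P$ gets the square $[x_i,x_i+k]\times[x_j,x_j+k]$ and the rectangle $[x_i-2,x_i-1]\times[x_j-2,x_j-2+C_{ij}]$.

The overlap $\phi(x,y)$ of this gadget is $3k$-Lipschitz in each variable. For $u,u'\in[k]$,
$$\phi(x_i+u,\,x_j+u')=uu'+C_{ij}.$$

**Gadgets 2 and 3.** The function
$$\psi_A(x)=\max_{i,u}\big(A_{iu}-u^2/2-3k|x-x_i-u|\big)$$
is piecewise linear, with $O(k^2)$ pieces of slope $\pm3k$. $P$ gets the histogram of height $\psi_A'+4k$ over $[-1,Z+1]$, and the rectangle $[-2Z-1,-Z+1]\times[0,4k]$. $Q$ gets the rectangle $[-2Z,0]\times[-2Z,2Z]$. On $\Omega$, their overlap is
$$\int_{-1}^x(\psi_A'+4k)+4k(Z+1-x),$$
which is $\psi_A(x)$ plus a known constant. Gadget 3 is the transposed construction for $B$, and contributes $\psi_B(y)$.

**Gadget 4.** $Q$ gets $[0,S]^2$ and $P$ gets $[0,S+Z]^2$, where $S$ exceeds the total area of all other pieces of both polygons. This gadget contributes at most $S^2$, with equality on $[0,Z]^2$. Outside $\Omega$ it contributes at most $S^2-S$, so there the total overlap is less than $S^2$. Hence the optimum lies in $\Omega$.

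**The optimum.** Given $(x,y)$, let $(i,u)$ and $(j,u')$ attain the maxima defining $\psi_A(x)$ and $\psi_B(y)$. The Lipschitz bound gives
$$\phi(x,y)+\psi_A(x)+\psi_B(y)\le A_{iu}+B_{ju'}+C_{ij}-(u-u')^2/2.$$
Conversely, for any $i,j,u,u'$, the left side is at least the right side at the point $(x_i+u,x_j+u')\in[0,Z]^2$. The right side is negative if $u\ne u'$ and positive if $u=u'$. So the maximum overlap is the maximum triangle weight plus a known constant.

**Making the polygons simple.** For each polygon, add a thin horizontal bar below all its pieces. From the bottom edge of each piece, drop a thin vertical corridor until it meets another piece or the bar. Choose the corridors to have disjoint $x$-ranges that avoid all vertex coordinates. A sweep finds them in $\tilde O(k^2)$ time.

The pieces are now joined in a tree, so their union is a simple orthogonal polygon. Each piece costs $O(1)$ additional vertices. With inverse-polynomial widths, the added area is less than half the spacing between possible triangle weights. The maximum weight is then recovered by rounding. ∎

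## 8. What remains open

Our hard instances for Theorem 1 use a growing number of edge directions, and $Q$ has a growing number of vertices. We prove no quadratic bound when either number is constant. Detecting three collinear points is also not covered. For orthogonal overlap, Theorem 3 ties any improvement of the exponent $3/2$ to subcubic algorithms for maximum-weight triangle, but does not determine the optimal exponent.

## References

- [A+26] M. Abrahamsen, S. Bhore, M. Buchin, J. Conradi, C. Jin, A. Nusser, C. Rehs. Algorithms and lower bounds for the maximum overlap of two polygons under translation. SODA 2026; arXiv:2510.05896.
- [AB89] F. Avnaim, J.-D. Boissonnat. Polygon placement under translation and rotation. *RAIRO Theor. Inform. Appl.*, 1989.
- [AE26] After ETH: Foundations of subexponential parameterized algorithms. arXiv:2612.03668.
- [AV26] J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
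- [B93] W. Banaszczyk. New bounds in some transference theorems in the geometry of numbers. *Math. Ann.*, 1993.
- [BH01] G. Barequet, S. Har-Peled. Polygon containment and translational min-Hausdorff-distance between segment sets are 3SUM-hard. *Int. J. Comput. Geom. Appl.*, 2001.
- [C+16] M. Cygan et al. On problems as hard as CNF-SAT. *ACM Trans. Algorithms*, 2016.
- [CIMY26] T. M. Chan, R. Itakura, Z. Ma, Y. Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012.
- [F26a] N. Fischer. Beyond 3SUM-hardness for geometric problems. arXiv:2610.32162.
- [F26b] N. Fischer. The Hyperclique Hypothesis is false. arXiv:2611.03880.
- [G03] V. Guruswami. Constructions of codes from number fields. *IEEE Trans. Inform. Theory*, 2003.
- [GO95] A. Gajentaan, M. Overmars. On a class of $O(n^2)$ problems in computational geometry. *Comput. Geom.*, 1995.
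- [H96] A. Hernández Barrera. Algorithms for deciding the containment of polygons. *Inform. Process. Lett.*, 1996.
- [HC26] Finding hypercliques faster than brute force. arXiv:2611.05082.
- [KN22] M. Künnemann, A. Nusser. Polygon placement revisited: (degree of freedom + 1)-SUM hardness and an improvement via offline dynamic rectangle union. SODA 2022.
- [L92] H. W. Lenstra, Jr. Algorithms in algebraic number theory. *Bull. Amer. Math. Soc.*, 1992.
- [MSW96] D. Mount, R. Silverman, A. Wu. On the area of overlap of translated polygons. *Comput. Vis. Image Underst.*, 1996.
- [MV13] D. Micciancio, P. Voulgaris. A deterministic single exponential time algorithm for most lattice problems based on Voronoi cell computations. *SIAM J. Comput.*, 2013.
- [S05] R. Schuler. An algorithm for the satisfiability problem of formulas in conjunctive normal form. *J. Algorithms*, 2005.
- [SH26] ETH is dead, long live SH. arXiv:2611.02650.
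- [SM73] L. Stockmeyer, A. Meyer. Word problems requiring exponential time. STOC 1973.
- [SXY26] B. Saha, Y. Xu, C. Ye. Furthest pair requires quadratic time in superconstant dimension under SETH. arXiv:2606.25887.
- [TV02] M. Tsfasman, S. Vlăduţ. Infinite global fields and the generalized Brauer–Siegel theorem. *Moscow Math. J.*, 2002.
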